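\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\TT}{\mathbb{T}^N}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bm}{\mathbf{m}}

\title[Backward uniqueness for non-symmetric parabolic equations]{Necessary and sufficient conditions for backward uniqueness in non-symmetric parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We characterize the second order parabolic operators on the torus, with smooth complex time-independent leading coefficients, for which backward uniqueness survives all bounded lower order perturbations. If the real and imaginary parts of the principal symbol Poisson commute, a logarithmic convexity estimate holds. Otherwise, an arbitrarily small smooth potential makes a nonzero solution vanish in finite time. We prove a similar alternative for real Ornstein--Uhlenbeck operators. In particular, backward uniqueness fails for the Kolmogorov equation with a smooth real potential, and the final law of a Langevin process need not determine its initial law.
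\end{abstract}
\maketitle

\section{Introduction and main results}

We are concerned with the recovery of an initial state from the state at a later time, for parabolic equations whose leading part is not symmetric and whose lower order coefficients depend on time.

Let $N\ge1$, $T>0$ and $\TT=(\R/2\pi\mathbb Z)^N$. Consider
\begin{equation}\label{E}
\begin{cases}
\partial_t y=\dv(A(x)\nabla y)+b(t,x)\cdot\nabla y+p(t,x)y &\text{in }(0,T)\times\TT,\\
y(0)=y_0\in L^2(\TT),
\end{cases}
\end{equation}
where $b$ and $p$ are bounded and complex valued. We suppose that $A=A_1+iA_2$, where $A_1,A_2$ are smooth real symmetric matrices and $A_1\ge\beta I$ for some $\beta>0$. Set
$$a_j(x,\xi)=A_j(x)\xi\cdot\xi,\qquad \{a_1,a_2\}=\partial_\xi a_1\cdot\partial_xa_2-\partial_xa_1\cdot\partial_\xi a_2 .$$

\noindent\textbf{Backward uniqueness problem.}\\
For which leading parts does $y(T)=0$ imply $y_0=0$, whatever the lower order terms?

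The quantitative form of this property is the logarithmic convexity estimate
\begin{equation}\label{LC}
\|y(t)\|_{L^2}\le C\|y(0)\|_{L^2}^{1-\mu(t)}\|y(T)\|_{L^2}^{\mu(t)},\qquad \mu(t)=\frac{t}{t+C(T-t)},\quad 0<t<T.
\end{equation}
Our first result solves the problem for \eqref{E}.

\begin{theorem}\label{thm1}
The following assertions are equivalent.
\begin{enumerate}
\item[(a)] $\{a_1,a_2\}=0$ on $\TT\times\R^N$.
\item[(b)] For each $R>0$ there is $C=C(A,T,R)$ such that \eqref{LC} holds for all solutions of \eqref{E} with $\|b\|_\infty,\|p\|_\infty\le R$.
\item[(c)] For $b=0$ and every $p\in C^\infty([0,T]\times\TT)$, the condition $y(T)=0$ implies $y_0=0$.
\end{enumerate}
If \textup{(a)} fails, there are counterexamples to \textup{(c)} with $y$ smooth and $p$ arbitrarily small in any given $C^k$ norm.
\end{theorem}

For $A=(1+i\sigma(x))I$, the bracket is $2|\xi|^2\xi\cdot\nabla\sigma$, so (a) means that $\sigma$ is constant. Thus, for every real $\varepsilon\ne0$, there is a smooth $p$ such that
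$$\partial_ty=\partial_x\big((1+i\varepsilon\sin x)\partial_xy\big)+p(t,x)y$$
has a nonzero solution on the circle which vanishes at time $T$.

In real scalar equations, the same phenomenon appears when the diffusion degenerates. Let $Q,B$ be real $N\times N$ matrices, with $Q$ symmetric and nonnegative. Consider real solutions $y\in C^1([0,T];\mathcal S(\R^N))$ of
\begin{equation}\label{OU}
\partial_ty+Bx\cdot\nabla y=\dv(Q\nabla y)+p(t,x)y\quad\text{in }(0,T)\times\R^N .
\end{equation}

\begin{theorem}\label{thm2}
The following assertions are equivalent.
\begin{enumerate}
\item[(a)] $B(\Ran Q)\subset\Ran Q$.
\item[(b)] For each $R>0$ there is $C=C(Q,B,T,R)$ such that \eqref{LC} holds for all solutions of \eqref{OU} with $\|p\|_\infty\le R$.
\item[(c)] For every real $p\in C^\infty([0,T]\times\R^N)$ which is bounded together with each of its $x$-derivatives, the condition $y(T)=0$ implies $y(0)=0$.
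\end{enumerate}
\end{theorem}

If $Q$ is singular, the Kalman rank condition excludes (a). Hence (c) fails for \emph{every} degenerate hypoelliptic Ornstein--Uhlenbeck operator. The Kolmogorov operator $\partial_t+v\cdot\nabla_x-\Delta_v$ yields the following consequence.

\begin{corollary}\label{cor}
Let $d\ge1$. There is a smooth force $F\colon[0,T]\times\R^{2d}\to\R^d$, bounded together with each of its $(x,v)$-derivatives, and there are two mutually singular probability densities on $\R^{2d}$, such that the solutions of
\begin{equation}\label{SDE}
dX_t=V_t\,dt,\qquad dV_t=F(t,X_t,V_t)\,dt+\sqrt2\,d\mathcal W_t
\end{equation}
with these initial densities have the same law at time $T$. Here $\mathcal W$ is a standard Brownian motion.
\end{corollary}

In 1960, Lions and Malgrange \cite{LM} proved backward uniqueness for time-dependent equations with a symmetric leading part. The logarithmic convexity method and its variants \cite{AN,BT,Gh} also allow a skew-symmetric part, provided that this part, or its commutator with the symmetric one, is suitably controlled. The implications (a)$\Rightarrow$(b) above are applications of this classical method. The new content of both theorems is (c)$\Rightarrow$(a).

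Symmetry is not needed when the equation depends analytically on time \cite{KT}. For analytic semigroups, an estimate of the type \eqref{LC} is given in \cite{Mi75}. Ait Ben Hassi, Chorfi and Maniar \cite{ACM} combined it with a Carleman estimate to recover initial temperatures in a non-self-adjoint system with time-independent coefficients. They also compare these two routes to logarithmic convexity. Equation \eqref{E} is in general covered by neither route. To our knowledge, it had remained undecided whether backward uniqueness holds for all such equations with smooth coefficients. The counterexamples of Miller \cite{Mi74} and of Del Santo and Prizzi \cite{DP} rely on leading coefficients which are not Lipschitz in time.

For Ornstein--Uhlenbeck equations without a potential, logarithmic convexity is studied in \cite{CM}. Wang and Zhang \cite{WZ} obtained backward uniqueness for Kolmogorov operators with coefficients independent of the transported variables, by a frequency decomposition. Uniqueness for Fokker--Planck equations with a terminal condition was proved in \cite{IORT} in several cases, including some nondegenerate diffusions and Ornstein--Uhlenbeck processes. Theorem \ref{thm2} and Corollary \ref{cor} show that these results do not extend to general smooth coefficients.

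Two features of our construction resemble the tools of \cite{ACM}, but act in the opposite direction. On the set $\omega$ where the bracket is nonzero, there are wave packets whose modulus is strictly logarithmically \emph{concave} in time. The Fursikov--Imanuvilov weight \cite{FI}, which in \cite{ACM} carries an observation from a subdomain to the whole domain, here carries the existence of such packets from $\omega$ to the whole torus. A random sum of packets gives an approximate solution, and a feedback potential makes it exact.

The packets go back to H\"ormander \cite{Ho}; see also \cite{DSZ}. The idea of joining modes where they are negligible goes back to Pli\'s \cite{Pl}, and Alinhac \cite{Al} used a nonzero bracket to obtain local non-uniqueness in Cauchy problems. A local construction would not suffice here, since local backward uniqueness fails even for the heat equation.

Section \ref{s2} contains the notation and the proof that the conditions (a) are sufficient. Their necessity and Corollary \ref{cor} are proved in Section \ref{s3}. The logarithmic convexity lemma is proved in the Appendix.

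\section{General framework}\label{s2}

\subsection{Notations}
The product $\zeta\cdot\zeta'$ on $\mathbb C^N$ is bilinear, and $a(x,\zeta)=A(x)\zeta\cdot\zeta$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2$ in the space variable. The positive constants $c,C$ may change at each occurrence.

In the construction for Theorem \ref{thm1}, the solution vanishes at time $0$, and we put $r=-t$ for $t<0$. A smooth function of $(t,x)$ is called \emph{moderate} if each of its derivatives, including that of order zero, is $O(r^{-n})$ for some $n$ as $r\to0$, uniformly in $x$. It is \emph{negligible} if each derivative is $O(r^n)$ for all $n$. The product of a moderate function and a negligible one is negligible. A negligible function extends smoothly by zero to $t\ge0$.

The leading parts of \eqref{E} and \eqref{OU} are autonomous. To disprove (c), it is therefore enough to construct $y$ and $p$ on some interval $[t_*,t^*)$, with $y(t)\ne0$ for all $t$, so that both extend smoothly by zero beyond $t^*$. One then shortens the interval if necessary and translates its left endpoint to $0$.

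\subsection{Well-posedness and sufficiency of the conditions}\label{s22}
The form associated with \eqref{E} is bounded on $H^1(\TT)$ and coercive up to a shift. Hence \eqref{E} has a unique solution in $C([0,T];L^2)\cap L^2(0,T;H^1)$. The operator $\dv(A\nabla\cdot)$, with domain $H^2$, generates an analytic semigroup. By maximal regularity, $y\in H^1(\tau,T;L^2)\cap L^2(\tau,T;H^2)$ for every $\tau>0$. If the coefficients, the initial value and a source term are smooth, so is the solution.

\begin{proof}[Proof of \textup{(a)$\Rightarrow$(b)$\Rightarrow$(c)} in both theorems]
Write \eqref{E} as $y'+Sy+Ky=f$, where
$$S=1-\dv(A_1\nabla\cdot),\qquad K=-i\dv(A_2\nabla\cdot),\qquad f=b\cdot\nabla y+(p+1)y.$$
Then $K$ is skew-symmetric and $\|f\|^2\le C\langle Sy,y\rangle$. The third order symbol of $[S,K]$ is a constant multiple of $\{a_1,a_2\}$. Under (a), the commutator thus has order at most two, and
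$$2|\Rea\langle Ky,Sy\rangle|=|\langle[S,K]y,y\rangle|\le C\langle Sy,y\rangle$$
for smooth $y$. By density, this holds on $H^2$. Lemma \ref{lemA} gives (b).

For \eqref{OU}, take $S=1-\dv(Q\nabla\cdot)$ and $K=Bx\cdot\nabla+\frac12\operatorname{tr}B$. Integration by parts gives
$$\langle Ky,Sy\rangle=\int_{\R^N}QB^\top\nabla y\cdot\nabla y\,dx .$$
Condition (a) is equivalent to $B^\top\ker Q\subset\ker Q$, and so implies $|Q^{1/2}B^\top\xi|\le C|Q^{1/2}\xi|$. Lemma \ref{lemA} applies again.

In both cases, (b) and $y(T)=0$ give $y(t)=0$ for $t>0$. Assertion (c) follows by continuity.
\end{proof}

\section{Solutions vanishing in finite time}\label{s3}

\subsection{Weight function}
In this subsection and the next, we assume that
$$\omega=\{x\in\TT:\ \{a_1,a_2\}(x,\cdot)\not\equiv0\}$$
is nonempty. For a smooth real function $\Psi$ and $(x,\xi)\in\TT\times\R^N$, set
\begin{equation}\label{vg}
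\zeta=\nabla\Psi(x)+i\xi,\qquad \bv=2A(x)\zeta,\qquad \bg=(\partial_xa)(x,\zeta)+\nabla^2\Psi(x)\bv .
\end{equation}

\begin{lemma}\label{lem1}
There are a real $\Psi\in C^\infty(\TT)$ and constants $c,C>0$ such that every $x\in\TT$ admits $\xi\in\R^N$ with
\begin{equation}\label{cond}
|\xi|\le C,\qquad \Rea a(x,\zeta)=-1,\qquad |\Ima\bv|\ge c,\qquad \Rea(\overline{\bv}\cdot\bg)\ge c .
\end{equation}
\end{lemma}

\begin{proof}
Fix a nonempty open set $\omega_0\Subset\omega$. As in \cite{FI}, choose a real $\eta^0\in C^\infty(\TT)$ with $\nabla\eta^0\ne0$ outside $\omega_0$. It suffices to take a Morse function and to move its finitely many critical points into $\omega_0$ by a diffeomorphism. We put $\Psi=\varepsilon\ee^{\lambda\eta^0}$, with $\lambda,\varepsilon>0$ to be chosen.

For each $x$, we first select $\xi_0$ with $a_1(x,\xi_0)=1$. The bracket is homogeneous of degree three in $\xi$, hence odd. For $x\in\omega_0$, compactness of $\overline{\omega_0}$ allows us to arrange $-\{a_1,a_2\}(x,\xi_0)\ge c_0$, with $c_0>0$ independent of $x$. For $x\notin\omega_0$, take
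$$\xi_0=\pm a_1(x,\nabla\eta^0)^{-1/2}\nabla\eta^0,$$
with the sign chosen so that $-\{a_1,a_2\}(x,\xi_0)\ge0$.

Let $\xi=\varrho\xi_0$, where $\varrho$ is the positive root of
$$\varrho^2+2\varrho A_2\xi_0\cdot\nabla\Psi=1+a_1(x,\nabla\Psi).$$
This equation is exactly $\Rea a(x,\zeta)=-1$. Note that $\Ima\bv=2(A_1\xi+A_2\nabla\Psi)$. Hence there are $\delta_0,c_1>0$, independent of $\lambda$ and $\varepsilon$, such that $\|\nabla\Psi\|_\infty\le\delta_0$ implies
$$\tfrac12\le\varrho\le2,\qquad|\Ima\bv|\ge c_1,\qquad\text{and}\qquad |\bv\cdot\nabla\eta^0|\ge c_1\ \text{ if }x\notin\omega_0 .$$

At $\zeta=i\xi$, a direct computation gives $\Rea(\overline{2A\zeta}\cdot\partial_xa(x,\zeta))=-\{a_1,a_2\}(x,\xi)$. Moreover,
$$\nabla\Psi=\lambda\Psi\nabla\eta^0,\qquad\nabla^2\Psi=\lambda\Psi(\lambda\nabla\eta^0\otimes\nabla\eta^0+\nabla^2\eta^0).$$
Therefore, as long as $\|\nabla\Psi\|_\infty\le\delta_0$,
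$$\Rea(\overline{\bv}\cdot\bg)\ge-\varrho^3\{a_1,a_2\}(x,\xi_0)+\lambda\Psi\big(\lambda|\bv\cdot\nabla\eta^0|^2-C_0\big),$$
with $C_0$ independent of $\lambda$ and $\varepsilon$. Fix $\lambda$ with $\lambda c_1^2\ge C_0+1$. Then fix $\varepsilon$ so small that $\|\nabla\Psi\|_\infty\le\delta_0$ and $C_0\lambda\Psi\le c_0/16$. The right-hand side is at least $c_0/16$ in $\omega_0$, and at least $\lambda\min\Psi$ elsewhere.
\end{proof}

With this function $\Psi$, we define, for $t=-r<0$,
$$\psi(t,x)=-\frac1{3r^3}+\frac{\Psi(x)}{r^2},\qquad \cP w=\ee^{-\psi}\big(\partial_t-\dv(A\nabla\cdot)\big)(\ee^\psi w).$$
Explicitly,
\begin{equation}\label{P}
\cP w=\partial_tw-\dv(A\nabla w)-2r^{-2}A\nabla\Psi\cdot\nabla w+qw,
\end{equation}
where $q=\partial_t\psi-\dv(A\nabla\psi)-a(x,\nabla\psi)$ is moderate and $|q|\le Cr^{-4}$ for $r\le1$.

\subsection{Proof of necessity for uniformly parabolic equations}
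We need three lemmas. They provide, in turn, the packets, a nondegenerate approximate solution, and an exact solution.

\begin{lemma}\label{lem2}
For each $(t_0,x_0)$ with $0<r_0=-t_0\le1/2$, there are smooth functions $w_0,\dots,w_N$, supported in $\{r_0/2\le r\le3r_0/2\}$, with the following properties.
\begin{enumerate}
\item[(i)] For every multi-index $\alpha$ in $(t,x)$ and every $n$,
$$|\partial^\alpha w_k|\le C_\alpha r_0^{-n_\alpha},\qquad|\partial^\alpha\cP w_k|\le C_{\alpha,n}r_0^n,$$
with constants and exponents independent of $(t_0,x_0)$.
\item[(ii)] The matrix with columns $(w_k,\nabla w_k)(t_0,x_0)$, $0\le k\le N$, has determinant $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi$ be given by Lemma \ref{lem1} at $x_0$, and let $\zeta,\bv,\bg$ be as in \eqref{vg}. Choose $\kappa>0$, independent of $x_0$, such that $\Rea(\overline{\bv}\cdot\bg)-\kappa|\bv|^2\ge\kappa$. With $\nu=\Ima\bv$ and $\nu'=\kappa\Rea\bv-\Rea\bg$, define
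$$Y=\frac{\nu'\otimes\nu+\nu\otimes\nu'}{|\nu|^2}-\frac{(\nu'\cdot\nu)\,\nu\otimes\nu}{|\nu|^4},\qquad Z=\kappa I+iY .$$
The matrix $Y$ is real, symmetric and bounded uniformly in $x_0$. Since $Y\nu=\nu'$, the vector $\bm=\bg-Z\bv$ is purely imaginary.

Put $h=r_0^2$, $s=(t-t_0)/h$ and $X=x-x_0$, with $|s|,|X|\le1$. For functions $\Theta,u$ of $(s,x)$,
\begin{equation}\label{wkb}
\big(\partial_t-\dv(A\nabla\cdot)\big)(u\ee^{\Theta/h})=\big(h^{-2}R_1u+h^{-1}R_2\big)\ee^{\Theta/h},
\end{equation}
where
\begin{align*}
R_1&=\partial_s\Theta-a(x,\nabla\Theta),\\
R_2&=\partial_su-2A\nabla\Theta\cdot\nabla u-\dv(A\nabla\Theta)u-h\dv(A\nabla u).
\end{align*}
Prescribe
$$\Theta|_{s=0}=\Psi(x)+i\xi\cdot X-\tfrac12ZX\cdot X,\qquad u_0|_{s=0}=1,\qquad u_k|_{s=0}=X_k\quad(k\ge1).$$
The equations $R_1=R_2=0$ determine recursively all $s$-derivatives of $\Theta$ and $u_k$ at $s=0$. These are smooth functions of $X$ and of $(x_0,\xi,Z,h)$, which we regard as independent parameters in a compact set, with $h\in[0,1]$. Borel's lemma with parameters provides smooth functions $\Theta,u_k$ with these Taylor series. Each of their derivatives is uniformly bounded. Each derivative of $R_1,R_2$ is uniformly $O(|s|^n)$ for all $n$.

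Let $G=\Theta-\Psi+s$. At $(s,X)=(0,0)$,
\begin{gather*}
G=0,\qquad\nabla G=i\xi,\qquad\partial_sG=1+a(x_0,\zeta),\\
\nabla^2G=-Z,\qquad\nabla\partial_sG=\bm,\qquad\partial_s^2G=\bv\cdot\bm .
\end{gather*}
By \eqref{cond}, this point is critical for $\Rea G$. Since $\bm$ is purely imaginary, the mixed second derivatives of $\Rea G$ vanish there, and
$$\partial_s^2\Rea G=-\Rea(\overline{\bv}\cdot\bm)=-\Rea(\overline{\bv}\cdot\bg)+\kappa|\bv|^2\le-\kappa .$$
Hence there is a uniform $\delta\in(0,1)$ such that $\Rea G\le-\frac\kappa4(s^2+|X|^2)$ for $|(s,X)|\le\delta$.

From $r=r_0(1-r_0s)$, we get
$$\psi+\frac1{3r_0^3}=\frac{\Psi(x)-s}{h}+O\Big(\frac{|s|}{r_0}\Big).$$
Thus $\Phi=\Theta/h-\psi-1/(3r_0^3)$ satisfies, by Young's inequality,
\begin{equation}\label{gauss}
|\ee^\Phi|\le C\exp\Big(-\frac{\kappa(s^2+|X|^2)}{8r_0^2}\Big),\qquad|(s,X)|\le\delta .
\end{equation}

Fix a cutoff $\vartheta$, supported in $|(s,X)|<\delta$ and equal to $1$ for $|(s,X)|\le\delta/2$. Set $w_k=\vartheta u_k\ee^\Phi$. A derivative of given order costs a fixed power of $r_0^{-1}$, which proves the first bound in (i).

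In $\partial^\alpha\cP w_k$, the terms containing a derivative of $\vartheta$ are $O(\ee^{-c/r_0^2})$ by \eqref{gauss}. By \eqref{wkb}, the others are bounded, for every $n$, by
$$C_{\alpha,n}r_0^{-n'_\alpha}|s|^n\ee^{-\kappa s^2/(8r_0^2)}\le C'_{\alpha,n}r_0^{n-n'_\alpha}.$$
This proves the second bound.

At $(t_0,x_0)$, we have $w_0=1$. For $k\ge1$, we have $w_k=0$ and $\nabla w_k$ is the $k$-th coordinate vector. This gives (ii).
\end{proof}

\begin{lemma}\label{lem3}
There are a moderate function $w$ and an integer $J$ such that $\cP w$ is negligible and
\begin{equation}\label{jet}
|(w,\nabla w)(t,x)|\ge r^J,\qquad0<r\le1/2,\quad x\in\TT .
\end{equation}
\end{lemma}

\begin{proof}
For $l\ge1$, let $\Sigma_l=\{2^{-l-1}<r\le2^{-l}\}\times\TT$. Consider the packets centered at a point of $\Sigma_l$. By Lemma \ref{lem2}, the determinant of $(w_k,\nabla w_k)_{0\le k\le N}$ equals $1$ at the center, and its Lipschitz constant is at most $2^{Cl}$. Hence there is a fixed $n_0$ such that its modulus is at least $1/2$ within distance $2^{-n_0l}$ of the center.

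In each $\Sigma_l$, choose a $2^{-n_0l}$-dense set of at most $C2^{n_0(N+1)l}$ centers. Denote the resulting packets by $w_{jk}$, where $j$ labels the centers, and put
$$w=\sum_{j,k}\gamma_{jk}w_{jk}.$$
Here the $\gamma_{jk}$ are independent random variables, uniformly distributed in the complex unit disc. At most $2^{Cl}$ packets meet $\Sigma_l$. Thus $w$ is moderate and $\cP w$ is negligible, with bounds independent of the $\gamma_{jk}$. In particular, $(w,\nabla w)$ has Lipschitz constant at most $2^{Ll}$ on $\Sigma_l$, for a deterministic $L$.

Fix $(t,x)\in\Sigma_l$ and a center $j$ in $\Sigma_l$ within distance $2^{-n_0l}$ of it. Condition on all variables except $\gamma_{j0},\dots,\gamma_{jN}$. The vector $(w,\nabla w)(t,x)$ is an affine function of these, with complex determinant of modulus at least $1/2$. Its density on $\mathbb C^{N+1}$ is therefore at most $4$, and
$$\mathbb P\big(|(w,\nabla w)(t,x)|\le2\cdot2^{-Jl}\big)\le C2^{-2(N+1)Jl}.$$

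Apply this at the points of a $2^{-(J+L)l}$-dense subset of $\Sigma_l$ with at most $C2^{(N+1)(J+L)l}$ elements. The Lipschitz bound gives
$$\mathbb P\Big(\inf_{\Sigma_l}|(w,\nabla w)|<2^{-Jl}\Big)\le C2^{(N+1)(L-J)l},$$
with $C$ independent of $J$ and $l$. For large $J$, the sum over $l\ge1$ is less than $1$. Some choice of the coefficients therefore satisfies \eqref{jet}.
\end{proof}

We cannot simply divide $\cP w$ by $w$, since $w$ may vanish. We first move the error away from the zeros.

\begin{lemma}\label{lem4}
Let $w$ be as in Lemma \ref{lem3}. For small $r$, there are negligible functions $z,p$ such that $W=w-z$ satisfies $\cP W=pW$ and $W(t)\ne0$ for each $t$.
\end{lemma}

\begin{proof}
Choose $L$ with $|\nabla^2w|\le r^{-L}$. Fix an integer $M\ge\max(3,J+L+1)$ and put $m=M+J+1$. Let
$$\chi=\chi_0(r^{-2m}|w|^2),$$
where $\chi_0$ is smooth, $0\le\chi_0\le1$, $\chi_0=0$ on $(-\infty,1/4]$ and $\chi_0=1$ on $[1,\infty)$. The function $\chi$ is moderate.

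\emph{Step 1: a Poincar\'e inequality.}
Fix $t$ and divide $\TT$ into equal cubes of side $\varrho\in[r^M/2,r^M]$. On each cube, $w$ differs from its affine Taylor polynomial at the center by at most $C\varrho^2r^{-L}\le C\varrho r^{J+1}$. By \eqref{jet}, after rescaling to the unit cube, the coefficient vector of this polynomial has norm at least $\varrho r^J$.

An affine function whose coefficient vector has norm one has modulus at least $c$ on a subset of the unit cube of measure at least $c$. This follows from equivalence of norms and the bound on its gradient. Consequently, for small $r$, each cube $\Omega$ contains a set $\Omega'$ with $|\Omega'|\ge c|\Omega|$ on which $|w|\ge c\varrho r^J\ge r^m$. On this set, $\chi=1$. Poincar\'e's inequality gives
$$\int_\Omega|u|^2\le C\varrho^2\int_\Omega|\nabla u|^2+C\int_{\Omega'}|u|^2.$$
Summing over the cubes, we obtain
\begin{equation}\label{poinc}
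r^{-2M}\|u\|^2\le C\Big(\|\nabla u\|^2+r^{-2M}\int_{\TT}\chi|u|^2\,dx\Big),\qquad u\in H^1(\TT).
\end{equation}

\emph{Step 2: a damped equation.}
In $\Rea\langle\cP u,u\rangle$, the last two terms of \eqref{P} contribute at least $-\frac\beta4\|\nabla u\|^2-Cr^{-4}\|u\|^2$. Since $M\ge3$, inequality \eqref{poinc} gives, for smooth $u$ and small $r$,
\begin{equation}\label{energy}
\frac12\frac{d}{dt}\|u\|^2+\frac\beta2\|\nabla u\|^2+cr^{-2M}\|u\|^2\le\Rea\langle(\cP+r^{-2M}\chi)u,u\rangle .
\end{equation}
Let $z$ be the smooth solution, on $[-1/2,0)\times\TT$, of the forward problem
\begin{equation}\label{z}
(\cP+r^{-2M}\chi)z=\cP w,\qquad z|_{t=-1/2}=0 .
\end{equation}

We show by induction on $k$ that $E_k=\sum_{|\alpha|=k}\|\partial_x^\alpha z\|^2$ is $O(r^n)$ for all $n$. Differentiating \eqref{z} gives, for $|\alpha|=k$,
$$\|(\cP+r^{-2M}\chi)\partial_x^\alpha z\|\le C_k\big(E_{k+1}^{1/2}+r^{-2}E_k^{1/2}+F_k\big),$$
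where
$$F_k=\|\cP w\|_{H^k}+r^{-n_k}\sum_{j<k}E_j^{1/2}$$
for some $n_k$. By the induction hypothesis, which is empty for $k=0$, we have $F_k=O(r^n)$ for all $n$.

Apply \eqref{energy} to $\partial_x^\alpha z$ and sum over $|\alpha|=k$. By Young's inequality, the terms involving $E_{k+1}$ and $E_k$ are absorbed on the left. For $r$ small depending on $k$, this yields
$$E_k'+cr^{-2M}E_k\le C_kF_k^2 .$$
Given $n$, we have $n/r\le cr^{-2M}$ near $t=0$. There, $(r^{-n}E_k)'\le C_kr^{-n}F_k^2\le C$, so $E_k=O(r^n)$. This closes the induction. Sobolev embedding, and equation \eqref{z} for the time derivatives, show that $z$ is negligible.

\emph{Step 3: the potential.}
By \eqref{z}, $\cP W=r^{-2M}\chi z$. For small $r$, we have $|z|\le r^m/12$, and so $|W|\ge r^m/4$ on the open set $\{|w|>r^m/3\}$. This set contains the support of $\chi$. Define
$$p=r^{-2M}\chi z/W$$
on it, and $p=0$ elsewhere. Then $p$ is smooth and negligible, and $\cP W=pW$. By Step 1, this open set meets every time slice, so $W(t)\ne0$.
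\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
In view of Section \ref{s22}, it remains to disprove (c) when (a) fails. Take $W$ and $p$ from Lemma \ref{lem4}, and set $y=\ee^\psi W$. For small $r>0$,
$$\partial_ty=\dv(A\nabla y)+py,\qquad y(t)\ne0 .$$
The functions $\psi$ and $W$ are moderate, and $\psi\le-r^{-3}/4$ for small $r$. Hence $y$ is negligible, and both $y$ and $p$ extend smoothly by zero to $t\ge0$. On $[-\tau,\infty)$, any given $C^k$ norm of $p$ tends to zero with $\tau$. A translation in time completes the proof.
\end{proof}

\subsection{Proof of necessity for Ornstein--Uhlenbeck equations}
Here the logarithmically concave modes are explicit. The drift turns an undamped frequency into a strongly damped one.

\begin{proof}[Proof of Theorem \ref{thm2}]
Assume that (a) fails. Then there is $e\in\ker Q$ with $|Q^{1/2}B^\top e|=1$.

\emph{Step 1: plane waves.}
Let $\mathsf C(t)$ be the positive definite solution of $\mathsf C'=B\mathsf C+\mathsf CB^\top+2Q$, $\mathsf C(0)=I$. The Gaussian
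$$\Gamma(t,x)=\ee^{t\operatorname{tr}B}(\det\mathsf C(t))^{-1/2}\exp\big(-\tfrac12\mathsf C(t)^{-1}x\cdot x\big)$$
solves \eqref{OU} with $p=0$. For $y=\Gamma W$, equation \eqref{OU} becomes $\cL W=pW$, where
$$\cL=\partial_t+B(t)x\cdot\nabla-\dv(Q\nabla\cdot),\qquad B(t)=B+2Q\mathsf C(t)^{-1}.$$
Note that $B(t)^\top e=B^\top e$.

For $k\ge k_0$, with $k_0$ large, put $t_k=T-2^{-k}$ and define
$$\zeta_k'=-B(t)^\top\zeta_k,\quad\zeta_k(t_k)=4^ke,\qquad\varphi_k=\zeta_k(t)\cdot x,\qquad\rho_k=Q\zeta_k\cdot\zeta_k .$$
Then $(\partial_t+B(t)x\cdot\nabla)\varphi_k=0$. Hence $\cL(\alpha_k\cos\varphi_k)=0$ whenever $\alpha_k'=-\rho_k\alpha_k$. By Taylor's formula,
$$Q^{1/2}\zeta_k(t)=4^k\big(-(t-t_k)Q^{1/2}B^\top e+O((t-t_k)^2)\big).$$
For large $k_0$, it follows that
\begin{equation}\label{rho}
\tfrac12\,16^k(t-t_k)^2\le\rho_k(t)\le2\cdot16^k(t-t_k)^2,\qquad t_k\le t\le T .
\end{equation}

\emph{Step 2: passing from one wave to the next.}
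Let $\varepsilon_k=2^{-k}/50$. The intervals $I_k=[t_k,t_k+4\varepsilon_k]$ are disjoint. For $k>k_0$, inequality \eqref{rho} gives
$$\rho_{k-1}\ge4^k/32,\qquad\rho_k\le4^k/64\qquad\text{on }I_k .$$
Normalize the amplitudes by $\alpha_{k_0}(t_{k_0})=1$ and $\alpha_k=\alpha_{k-1}$ at the midpoint of $I_k$. Let $I_k^-$ and $I_k^+$ be the first and last quarters of $I_k$. Then
\begin{equation}\label{ratio}
\frac{\alpha_k}{\alpha_{k-1}}\le\ee^{-2^k/3200}\ \text{ on }I_k^-,\qquad\frac{\alpha_{k-1}}{\alpha_k}\le\ee^{-2^k/3200}\ \text{ on }I_k^+ .
\end{equation}
The amplitudes are nonincreasing in time. By induction, $\alpha_k\le\ee^{-2^k/3200}$ on $[t_k,T]$ for $k>k_0$.

Choose smooth cutoffs $\vartheta_k(t)$ which rise from $0$ to $1$ in the interior of $I_k^-$, return to $0$ in the interior of $I_{k+1}^+$, and satisfy $|\vartheta_k^{(j)}|\le C_j2^{jk}$. On $[t_{k_0+1},T)$, set
$$w=\sum_{k\ge k_0}\vartheta_k\alpha_k\cos\varphi_k,\qquad g=\cL w=\sum_{k\ge k_0}\vartheta_k'\alpha_k\cos\varphi_k .$$
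The error $g$ is supported in the interiors of the intervals $I_k^\pm$, $k>k_0$.

\emph{Step 3: a real potential.}
On $I_k^\pm$, regard $w$ and $g$ as functions of $(t,\varphi_{k-1},\varphi_k)$, periodic in the last two variables. On such functions,
$$\cL=\partial_t-\sum_{i,j\in\{k-1,k\}}(Q\zeta_i\cdot\zeta_j)\,\partial_{\varphi_i}\partial_{\varphi_j}.$$
The coefficients, and each of their time derivatives, are $O(16^k)$. Call a family of such functions \emph{small} if each derivative in these three variables is $O(2^{-nk})$ for all $n$.

Let $\alpha,\varphi,\rho$ refer to the dominant wave, whose index is $k-1$ on $I_k^-$ and $k$ on $I_k^+$. By \eqref{ratio}, both $w/\alpha-\cos\varphi$ and $g/\alpha$ are small. By \eqref{rho}, $\rho\ge1$ if $k_0$ is large. Therefore
$$D:=w^2+Q\nabla w\cdot\nabla w=\alpha^2(\cos^2\varphi+\rho\sin^2\varphi+\text{small})\ge\alpha^2/2 .$$

Put $U=g/(2D)$ on the intervals $I_k^\pm$, and $U=0$ elsewhere. Then $U$ is smooth and $\alpha U$ is small. For $W=w+Uw^2$, the product rule gives
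\begin{align*}
\cL W&=g-2UQ\nabla w\cdot\nabla w+w\big(w\cL U+2Ug-4Q\nabla U\cdot\nabla w\big)\\
&=w\big(2Uw+w\cL U+2Ug-4Q\nabla U\cdot\nabla w\big).
\end{align*}
Increase $k_0$ so that $|Uw|\le1/2$. Then $\cL W=pW$, where
$$p=\frac{2Uw+w\cL U+2Ug-4Q\nabla U\cdot\nabla w}{1+Uw}.$$
This function is real. It is small on $I_k^\pm$ and vanishes elsewhere.

Returning to $(t,x)$ and using the bound on $\alpha_k$, we obtain, for all $j,l,n$,
$$|\partial_t^j\nabla^lp|+|\partial_t^j\nabla^lW|\le C_{j,l,n}(1+|x|)^j(T-t)^n .$$
Thus $p$ extends smoothly by zero beyond $T$, with bounded $x$-derivatives. The solution $y=\Gamma W$ extends by zero as a smooth function with values in $\mathcal S(\R^N)$. Finally, $w(t,0)>0$ and $1+Uw\ge1/2$, so $y(t,0)>0$ for $t<T$. This disproves (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{thm2}, there are real $p,y$ such that
$$\partial_ty+v\cdot\nabla_xy=\Delta_vy+py,\qquad y(0)\ne0,\qquad y(T)=0 .$$
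We remove the potential by a Doob transform. Let $Z_s^{t,x,v}$ solve \eqref{SDE} with $F=0$, starting from $(x,v)$ at time $t$, and set
$$H(t,x,v)=\mathbb E\exp\Big(\int_t^Tp(s,Z_s^{t,x,v})\,ds\Big).$$
This function is bounded above and below by positive constants. Its $(x,v)$-derivatives are bounded, because $Z_s^{t,x,v}$ is affine in $(x,v)$ with a deterministic linear part. By the Feynman--Kac formula,
$$\partial_tH+v\cdot\nabla_xH+\Delta_vH+pH=0,$$
so $H$ is also smooth in time. With $F=2\nabla_v\log H$, the function $f=Hy$ satisfies
$$\partial_tf+v\cdot\nabla_xf=H\Delta_vy-y\Delta_vH=\Delta_vf-\dv_v(Ff).$$
It is a Schwartz function of $(x,v)$, and $\int f(0)=\int f(T)=0$. Hence the positive and negative parts of $f(0)$ have the same nonzero mass. Dividing by this mass gives two mutually singular probability densities $f_+$ and $f_-$.

For $\phi\in C_c^\infty(\R^{2d})$, let $u(t,x,v)$ be the expectation of $\phi(X_T,V_T)$ for \eqref{SDE} started from $(x,v)$ at time $t$. It has bounded spatial derivatives and solves the backward Kolmogorov equation. Thus $\int u(t)f(t)$ is constant in time, and it vanishes at $T$. We conclude that $\int u(0)f_+=\int u(0)f_-$ for every $\phi$, which is the equality of the final laws.
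\end{proof}

\begin{remark}
The potential in Theorem \ref{thm1} must depend on time, since otherwise the solutions are analytic for $t>0$. One can nevertheless obtain an autonomous nonlinear example. Extend $p$ smoothly to $\R\times\TT$ and consider
$$\partial_ty=\dv(A\nabla y)+p(\theta,x)y,\qquad\partial_t\theta=\Delta\theta+1 .$$
This is a smooth, strongly parabolic system for the real unknowns $\Rea y,\Ima y,\theta$. The distinct initial states $(y_0,0)$ and $(0,0)$ lead to the same state at time $T$.
\end{remark}

\begin{remark}
For the Kolmogorov equation, the potential must depend on the position. Indeed, if $p=p(t,v)$, one can take the Fourier transform in $x$ and apply Lemma \ref{lemA} at each frequency $\xi$, with $S=1-\Delta_v$ and $K=i\xi\cdot v$. The force in Corollary \ref{cor} depends on the velocity. We do not settle the case of forces $F(t,x)$.
\end{remark}

\appendix
\section{Logarithmic convexity}

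The following lemma is a version of the classical argument in \cite{AN,BT,Gh}; compare the Appendix of \cite{ACM}.

\begin{lemma}\label{lemA}
Let $S\ge1$ be self-adjoint and $K$ skew-symmetric on a Hilbert space $\mathcal H$. Let $y\in C([0,T];\mathcal H)$ belong to $H^1(\tau,T;\mathcal H)\cap L^2(\tau,T;D(S))$ for all $\tau>0$. Assume that, for some $\gamma>0$ and almost every $t$, we have $y(t)\in D(K)$ and
$$y'+Sy+Ky=f,\qquad\|f\|^2\le\gamma\langle Sy,y\rangle,\qquad|\Rea\langle Ky,Sy\rangle|\le\gamma\langle Sy,y\rangle .$$
Then \eqref{LC} holds in the norm of $\mathcal H$, with $C=(3+2\gamma)\ee^{3\gamma T}$.
\end{lemma}

\begin{proof}
Let $E=\|y\|^2$. We have
$$E'=-2\langle Sy,y\rangle+2\Rea\langle f,y\rangle,\qquad2|\langle f,y\rangle|\le\langle Sy,y\rangle+\gamma E.$$
In particular $E'\le\gamma E$, so we may assume $y(0)\ne0$. On the maximal initial interval where $E>0$, put $\mathcal N=\langle Sy,y\rangle/E\ge1$. Then
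\begin{align*}
E\mathcal N'&=-2\|(S-\mathcal N)y\|^2+2\Rea\langle f,(S-\mathcal N)y\rangle-2\Rea\langle Ky,Sy\rangle\\
&\le\tfrac12\|f\|^2+2\gamma\langle Sy,y\rangle\le3\gamma E\mathcal N .
\end{align*}
The function $\ell=\gamma t-\log E$ satisfies $\mathcal N\le\ell'\le(3+2\gamma)\mathcal N$. Hence
$$\ell'(t_2)\le C\ell'(t_1)\qquad\text{for almost all }t_1<t_2 .$$
Thus $\ell$ stays bounded, and $E>0$ on $[0,T]$. Integrating over $0<t_1<t<t_2<T$ gives
$$t\big(\ell(T)-\ell(t)\big)\le C(T-t)\big(\ell(t)-\ell(0)\big).$$
Equivalently, $\ell(t)\ge(1-\mu(t))\ell(0)+\mu(t)\ell(T)$. It follows that
$$E(t)\le\ee^{\gamma T}E(0)^{1-\mu(t)}E(T)^{\mu(t)},$$
which implies \eqref{LC}.
\end{proof}

\end{document}
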